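\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{stmaryrd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
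\newcommand{\vt}{\vartheta}
\newcommand{\nn}{\check{n}}

\begin{document}

\title[Gross--Siebert Smoothings and del Pezzo Pairs]{Gross--Siebert Smoothings of Toric Surfaces Cover the Moduli of del~Pezzo Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prince used the Gross--Siebert algorithm to attach to a Fano polygon $P$ a formal one-parameter partial smoothing of the toric surface $X_P$. We let all the slab coefficients vary and determine the resulting family on its whole domain of convergence. Every fiber is a log del~Pezzo surface with a log canonical anticanonical divisor, and every such pair is a fiber for some $P$. The family is miniversal at its toric fiber, and is flat over the moduli stack of pairs everywhere. If $X_P$ is not $\Q$-Gorenstein smoothable we give the homogeneous co-ordinate ring in closed form, without scattering. If it is, we identify the fibers by their periods.
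\end{abstract}

\maketitle

\section{Introduction}

The classification of log del~Pezzo surfaces proposed in \cite{ACC} replaces a surface by the Fano polygons of its toric degenerations. Prince \cite{Prince} found a way back from the polygon to the surface in the Gross--Siebert algorithm \cite{GS}. His main theorem \cite[Theorem~1.1]{Prince} attaches to a Fano polygon $P$ a flat family over $\Spec\C[\alpha]\llbracket t\rrbracket$. It is the Mumford degeneration of $X_P$ when $\alpha=0$, and near each vertex it is modelled on a $\Q$-Gorenstein smoothing. This family is formal in $t$ and follows a single direction of deformation, and the theorem does not say which complex surfaces the method produces.

Here we answer that question. A \emph{del~Pezzo pair} $(X,D)$ is a del~Pezzo surface $X$ with quotient singularities together with a divisor $D\in|{-K_X}|$ such that $(X,D)$ is log canonical. Let $\cM$ be the stack of $\Q$-Gorenstein families of such pairs. We show that the surfaces produced by Prince's construction are exactly the del~Pezzo pairs, and that his families, with all their parameters restored, form a flat cover of $\cM$.

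The closest earlier results concern the mirror algebras of Gross--Hacking--Keel \cite{GHK}. The ring behind Prince's family is a Rees algebra of the mirror algebra of a Looijenga pair. This pair is negative semi-definite if $X_P$ is $\Q$-Gorenstein smoothable, and positive otherwise. In the positive case the mirror algebra is polynomial in its parameters \cite[Theorem~0.2]{GHK}, and Lai--Zhou \cite{LZ} identified its fibers over the torus. Corti \cite{Corti}, following Hacking, uses this in a sketch of a proof of \cite[Conjecture~A]{ACC}. In the semi-definite case Barrott \cite{Barrott} proved convergence for a boundary of type $I_4$. The recent preprint \cite[Theorem~A]{Painleve} proves convergence for semi-definite pairs, and obtains a family of Gorenstein surfaces with a smooth ample anticanonical curve. Ruddat--Siebert \cite{RS} computed periods, and proved analyticity and log versality near the degenerate fiber, for toric degenerations in any dimension.

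We claim no novelty for convergence, although we include a proof. A Gorenstein surface with a smooth ample anticanonical curve may, however, be the cone over that curve. To our knowledge it was not known that such cones never occur, nor which surfaces do occur. Settling this is the main step below.

\subsection*{Overview}

Let $M\cong\Z^2$ be a lattice with dual $N$, and fix an identification $\wedge^2M=\Z$. For an edge $e$ of a Fano polygon $P\subset N_\R$ let $m_e\in M$ be its primitive inner normal, $h_e$ its height and $\ell_e$ its lattice length. Put $k_e=\lfloor\ell_e/h_e\rfloor$ and $n=\sum_ek_e$; this is the singularity content of \cite{AK}. The general slab function on the ray through $m_e$ is
\[
f_e=1+a_{e,1}z^{m_e}+\dots+a_{e,k_e}z^{k_em_e}.
\]
We call $P$ a \emph{T-polygon} if $\ell_e=k_eh_e$ for all $e$, and in that case we put $q=\prod_ea_{e,k_e}^{h_e}$. Set
\[
S_P=\begin{cases}\{a\in\C^n:|q|<1\}&\text{if $P$ is a T-polygon,}\\ \C^n&\text{otherwise.}\end{cases}
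\]
The algorithm gives a graded ring $R$ whose structure constants converge on $S_P$, and hence a family $(\cX_P,\cD_P)\to S_P$. Prince's parameter $t$ is recovered by rescaling the $a_{e,j}$, and his family is then the expansion at $t=0$ along a curve in the space of coefficients (\S\ref{sec:t}).

\begin{thm}\label{thm:main}
Let $P$ be a Fano polygon.
\begin{enumerate}
\item The family $(\cX_P,\cD_P)\to S_P$ is flat, projective and $\Q$-Gorenstein, and all its fibers are del~Pezzo pairs.
\item Its germ at $a=0$ is the miniversal $\Q$-Gorenstein deformation of $X_P$ with its toric boundary.
\item The classifying map $S_P\to\cM$ is flat. It is smooth at every point whose fiber has only $\Q$-Gorenstein rigid singularities.
\end{enumerate}
Conversely, every del~Pezzo pair is a fiber of $(\cX_P,\cD_P)$ for some Fano polygon $P$.
\end{thm}

The base cannot be enlarged, and the map in (3) need not be smooth everywhere; see Remark~\ref{rem:sharp} and \S\ref{sec:quadric}. We prove the theorem by computing the fibers. Call a Laurent polynomial \emph{mutable} if, for every edge $e$ and every $j>0$, the sum of its terms with $m_e\wedge m=j$ is divisible by $f_e^{\,j}$.

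\begin{thm}\label{thm:explicit}
Let $P$ be a Fano polygon.
\begin{enumerate}
\item If $P$ is not a T-polygon then $\cX_P=\Proj\bigoplus_{d\ge0}R_d$, where $R_d$ consists of the mutable elements of $\C[a][M]$ whose exponents $m$ satisfy $y_\sigma\wedge m\le d$ for all $\sigma$. The finitely many vectors $y_\sigma\in M$ are given in Lemma~\ref{lem:dual}.
\item If $P$ is a T-polygon and $q\ne0$ then the fiber is a del~Pezzo surface with at worst du~Val singularities, with boundary $\C^*/q^\Z$. Every del~Pezzo pair $(X,D)$ with $D$ smooth and $X$ $\Q$-Gorenstein deformation equivalent to $X_P$ occurs in this one family.
\end{enumerate}
\end{thm}

Sections~\ref{sec:affine}--\ref{sec:convergence} construct the family. Section~\ref{sec:corners} treats the fibers with nodal boundary. It uses the positive chamber of \cite{GHKK} and the tropical pairing of Mandel \cite{Mandel1} (see also \cite{CMMM}), and on the way it reproves the basis theorem of \cite{LZ} without periods. Section~\ref{sec:smooth} treats the fibers with smooth boundary. There the periods of closed cycles are monomials, as in \cite{RS}, but these do not detect cones. We exclude cones by computing the regularized periods of \emph{non-compact} cycles, and then use deformations of negative weight in the manner of Pinkham \cite{Pinkham} and M\'erindol \cite{Merindol}. Section~\ref{sec:moduli} completes the proof of Theorem~\ref{thm:main}.

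\section{Affine Manifolds from Polygons}\label{sec:affine}

It is convenient to allow partial smoothings and non-primitive vertices.

\begin{definition}
A \emph{weighted polygon} is a lattice polygon $P\subset N_\R$ with the origin in its interior, together with integers $k_e\ge0$ such that $r_e:=\ell_e-k_eh_e\geq0$ for every edge $e$. The ray $\rho_e=\R_{\ge0}m_e$ is a \emph{corner} if $r_e>0$.
\end{definition}

Factor $f_e=\prod_{i\in I_e}(1+\alpha_iz^{m_e})$, and write $m_i=m_e$ and $h_i=h_e$ for $i\in I_e$. Put $a_e=\prod_{i\in I_e}\alpha_i$, and $m(b)=\sum_ib_im_i$ for $b\in\Z^n$. We mostly use the roots $\alpha_i$ as parameters. All our constructions depend only on the $f_e$, so they descend to the coefficients $a_{e,j}$. Setting some $\alpha_i$ to zero amounts to lowering the weights, which creates a corner.

Let $\nu(m)=\max_{u\in P}\langle-u,m\rangle$, so that $Q=\{\nu\le1\}$ is the polar polygon. The function $\nu$ has integral slopes, $\nu(m_e)=h_e$, and $\nu$ has kink $\ell_e$ along $\rho_e$. The polygon is Fano exactly when the slopes are primitive.

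Let $B$ be $M_\R\setminus\{0\}$ with the affine structure which is standard away from the $\rho_e$, and in which vectors and monomials are transported across $\rho_e$ by
\begin{equation}\label{eq:transport}
m\mapsto m+k_e\langle\nn,m\rangle m_e,\qquad z^m\mapsto z^m\big(a_ez^{k_em_e}\big)^{\langle\nn,m\rangle}.
\end{equation}
Here, and whenever we cross a wall, $\nn$ is the primitive normal which is positive on the side we come from. Thus $B$ arises from Prince's affine manifold by sliding all its singularities to the origin, as in \cite{GHK}.

A homogeneous piecewise linear function $\psi$ with kink $c$ along $\rho_e$ in $M_\R$ has kink
\begin{equation}\label{eq:kink}
c-k_e\psi(m_e)
\end{equation}
in $B$. So $\nu$ is convex on $B$, with kinks $r_e$. Conversely, given the rays and their weights, any positive homogeneous piecewise linear function which has integral slopes and is convex on $B$ defines a weighted polygon, with weight zero on any new rays.

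Let $\tilde B$ be the universal cover of $B$, with its developing map to $\R^2\setminus\{0\}$.

\begin{lem}\label{lem:develop}
If there is no corner then $\tilde B$ is the half-plane on which the linear function $\nu$ is positive, and the deck group is generated by a shear through an integer $\delta>0$. If there is a corner then the developing map is the universal covering of $\R^2\setminus\{0\}$.
\end{lem}

\begin{proof}
With no corner, $\nu$ is linear on $\tilde B$. The periodic curve $\{\nu=1\}$ develops bijectively onto a line, and the first claim follows.

Suppose that there is a corner, and that $\tilde B$ has finite total angle in one direction. Then a tail of $\tilde B$ is a sector of angle less than $\pi$ which contains infinitely many fundamental domains. Fix a lattice point $p$ in it, and let $u_1,u_2,\dots$ be the successive slopes of $\nu$ beyond $p$. By convexity the integers $u_j(p)$ decrease strictly, so $u_j(p)<0$ for some $j$. Since $u_j$ is positive on its own cone, it is positive on all later rays of the sector, including the limiting one. As $\nu\ge u_j$, the region $\{\nu\le1\}$ has finite area there. This is impossible, because each fundamental domain contributes the area of $Q$.
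\end{proof}

Suppose for the rest of this section that there is a corner. For $y\in\tilde B$ let $H_y\subset\tilde B$ be the open half-plane of points at an angle between $0$ and $\pi$ from $y$. The linear function $y\wedge(\cdot)$ is positive on it. For $y,p\in B$ choose a lift of $y$ and put
\[
\psi(y,p)=\max\big(\{0\}\cup\{y\wedge\tilde p:\text{$\tilde p\in H_y$ is a lift of $p$}\}\big),\qquad\psi(y,0)=0.
\]
This is a truncation of the pairing of \cite{Mandel1}. By Lemma~\ref{lem:develop} only finitely many lifts are involved, and $\psi$ is continuous. The function $\psi(y,\cdot)$ is convex on $B$. Indeed, on $\tilde B$ it is the maximum, over the lifts $\tilde y$, of the convex functions equal to $\tilde y\wedge(\cdot)$ on $H_{\tilde y}$ and to zero elsewhere.

\begin{lem}\label{lem:dual}
For a cone $\sigma\subset\tilde B$ between consecutive corners, let $y_\sigma$ be the lattice point such that $\sigma\subset H_{y_\sigma}$ and $\nu=y_\sigma\wedge(\cdot)$ on $\sigma$. Denote its image in $B$ also by $y_\sigma$. Then $\nu=\max_\sigma\psi(y_\sigma,\cdot)$. If $P$ is Fano then each $y_\sigma$ is primitive.
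\end{lem}

\begin{proof}
By convexity $\nu\ge y_\sigma\wedge(\cdot)$ on $H_{y_\sigma}$, with equality on $\sigma$. The last claim is the primitivity of the slopes of $\nu$.
\end{proof}

\section{Theta Functions and the Formal Family}\label{sec:theta}

\subsection{Broken lines}

Let $\mathfrak D$ be the consistent scattering diagram over $\C\llbracket\alpha\rrbracket$ generated by the lines $(\R m_e,f_e)$, as in \cite{GPS}. Crossing a wall with function $f$ acts by $z^m\mapsto z^mf^{\langle\nn,m\rangle}$. A broken line for $p\in M\setminus\{0\}$ comes in from infinity carrying $z^p$. It moves with velocity $-m$ while it carries $cz^m$, and at each wall it replaces its monomial by a term of the image. For $y$ of irrational slope, $\vt_p(y)$ is the sum of the final monomials of the broken lines ending at $y$. We put $\vt_0=1$. We use the following standard facts.

\begin{enumerate}
\item[(T1)] Every added wall is a ray $\R_{\le0}m(b)$ with function $(1+\alpha^bz^{m(b)})^c$, where $c\in\N$. The same positivity holds if the initial lines are translated \cite[Theorem~1.13, Proposition~C.13]{GHKK}.
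\item[(T2)] The series $\vt_p(y)$ for different $y$ are related by wall crossing \cite{CPS}. We have $\vt_{p_1}\vt_{p_2}=\sum_pc^p_{p_1p_2}\vt_p$ with $c^p_{p_1p_2}\in\N\llbracket\alpha\rrbracket$. To any finite order, $c^p_{p_1p_2}$ is the coefficient of $z^p$ in $\vt_{p_1}(y)\vt_{p_2}(y)$ for $y$ near $p$ \cite[Proposition~6.4]{GHKK}.
\end{enumerate}
The monomial $\alpha^b$ occurs in $c^p_{p_1p_2}$ only if $p=p_1+p_2+m(b)$. We write $\langle f\rangle$ for the coefficient of $\vt_0$ in $f$. It is the constant term of $f(y)$, and constant terms are unchanged by wall crossing.

The function on $\rho_e$ is $f_eg_e$, where $g_e$ is a series in $z^{-m_e}$ with constant term $1$. The highest term of $f_eg_e$ is $a_ez^{k_em_e}$. So a broken line goes straight on in $B$ exactly when its monomial is transported by \eqref{eq:transport}, and
\begin{equation}\label{eq:bend}
\text{\emph{a bend in $B$ at a point $y'$ adds a negative multiple of $y'$ to the exponent.}}
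\end{equation}
Fix a lift of $y$ to $\tilde B$. For a lift $\tilde p$ of $p$, let $z^{\tilde p}$ denote the transport of $z^p$ from $\tilde p$ to $y$. Its coefficient is a monomial in $\alpha$.

\begin{lem}\label{lem:broken}
Let $m$ be an exponent of $\vt_p(y)$.
\begin{enumerate}
\item We have $d\nu_y(m)\le\nu(p)$. The sum of the terms for which equality holds is $\Theta_p=\sum_{\tilde p\in\sigma}z^{\tilde p}$, where $\sigma\subset\tilde B$ is the maximal closed domain of linearity of $\nu$ containing $y$.
\item If there is a corner then $y\wedge m\le\psi(y,p)$. If moreover $\psi(y,p)>0$ then equality holds for exactly one term, which is $z^{\tilde p}$ for some $\tilde p\in H_y$.
\end{enumerate}
\end{lem}

\begin{proof}
Along a broken line $d\nu(m)$ starts at $\nu(p)$. It drops at each corner by convexity, it drops at each bend by \eqref{eq:bend}, and it is otherwise constant. The lines on which it never drops are the half-lines $y+\R_{\ge0}\tilde p$ inside $\sigma$. This proves (1).

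For (2) we may assume that $y\wedge m>0$. Traced backwards, the line leaves $y$ in the direction $m$ and enters $H_y$. By \eqref{eq:bend}, undoing a bend in $H_y$ strictly increases $y\wedge m$. So the line stays in $H_y$, and its initial exponent is a lift $\tilde p\in H_y$ with $y\wedge\tilde p\ge y\wedge m$. Equality holds only for the half-line $y+\R_{\geq0}\tilde p$, which is a broken line for every $\tilde p\in H_y$. The maximizing lift is unique because $y$ has irrational slope.
\end{proof}

By (T2) and Lemma~\ref{lem:broken}(1), $c^p_{p_1p_2}=0$ unless $\nu(p)\le\nu(p_1)+\nu(p_2)$. So $A=\bigoplus_p\C\llbracket\alpha\rrbracket\vt_p$ is an algebra, filtered by the spans $A_{\le d}$ of the $\vt_p$ with $\nu(p)\le d$. We define
\[
R=\bigoplus_{d\ge0}A_{\le d}\,s^d,\qquad\cX=\Proj R,\qquad\cD=\{s=0\}.
\]
At $\alpha=0$ this is the toric surface of $Q$ with its boundary. The form $\Omega=\dlog z_1\wedge\dlog z_2$ is invariant under wall crossing.

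\subsection{Local models at vertices}

\begin{lem}\label{lem:vertex}
Let $P$ be Fano, let $e$ be an edge and put $h=h_e$. To every finite order in $\alpha$, the open set $\{\vt_{m_e}s^h\ne0\}$ of $\cX$ is
\[
\Big\{u_-u_+=v^{r_e}\prod_{i\in I_e}(v^h+\alpha_i)\Big\}\Big/\mu_h.
\]
Here $\cD=\{v=0\}$, $v^h=z^{-m_e}$ and $\Omega=\pm\dlog u_-\wedge\dlog v^h$.
\end{lem}

\begin{proof}
Use subscripts $\pm$ for the two chambers adjacent to $\rho_e$, with $\nn$ positive on the minus side. Identify their Laurent rings by $z_-^m=z_+^m(f_eg_e)^{\langle\nn,m\rangle}$, and adjoin a root $v$ of $v^h=z^{-m_e}$, with Galois group $\mu_h$. Choose $m_0$ with $\langle\nn,m_0\rangle=1$ and put
\[
u_-=z_-^{m_0}v^{d\nu_-(m_0)},\qquad u_+=z_+^{-m_0}v^{-d\nu_+(m_0)}.
\]
Then $u_-u_+=v^{\ell_e}f_eg_e$ and $z_\mp^m=u_\mp^{\pm\langle\nn,m\rangle}v^{-d\nu_\mp(m)}$. Wall crossing preserves the grading by $\langle\nn,m\rangle$. Read the part of $\vt_p$ of non-negative degree in the minus chamber, and the rest in the plus chamber. Lemma~\ref{lem:broken}(1) shows that $\vt_pv^{\nu(p)}$ is a polynomial in $u_-,u_+,v$. Also $\vt_{m_e}v^h$ is a unit, since it is $1$ modulo $\alpha$.

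So $s\mapsto v$ maps the ring of our open set to the ring of invariant functions on $\{u_-u_+=v^{\ell_e}f_eg_e\}$. Modulo $\alpha$ this is the usual chart of $X_P$ at the vertex $m_e/h$ of $Q$. Both rings are flat, so the map is an isomorphism, and the same argument identifies the divisors. Finally we absorb the unit $g_e$ into $u_+$.
\end{proof}

\subsection{The parameter $t$}\label{sec:t}

Let $\phi$ be an integral, strictly convex function on the fan with rays $\rho_e$. Replace $\alpha_i$ by $t^{\phi(m_i)}\alpha_i$ and $\vt_p$ by $t^{\phi(p)}\vt_p$. The term $\alpha^b$ of $c^p_{p_1p_2}$ is then multiplied by $t$ to the power
\[
\phi(p_1)+\phi(p_2)+\sum_ib_i\phi(m_i)-\phi(p)\geq0.
\]
Call the resulting ring $R^\phi$. Its walls are those of Prince's structure, whose only joint with scattering is the origin.

The identification of $\Proj R^\phi$ with the scheme glued in \cite[\S\S7--9]{Prince} is an instance of the theory of \cite{GHS}, and we recall the reason. By (T2) the theta functions are compatible with all change of chamber maps. They are regular at the boundary vertices by the proof of Lemma~\ref{lem:vertex}, which gives the local model of \cite[\S8]{Prince} once $t$ is inserted. On a cone $\tau$ of the fan, a term of $\vt_p(y)$ has order zero only if $p$ and all $m_i$ with $b_i>0$ lie in $\tau$. The broken line then stays inside $\tau$, where wall exponents lie in $-\tau$, so $b=0$. Thus the theta functions lift the monomial basis on the central fiber, and flatness gives the identification.

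Prince's family is the restriction to a polynomial curve $a(\alpha)$ through the origin. For a number $t\ne0$, the fiber of $R^\phi$ is the fiber of $R$ at $(t^{\phi(m_i)}\alpha_i)_i$. We therefore set $t=1$ from now on.

\section{Convergence}\label{sec:convergence}

\begin{prop}\label{prop:convergence}
If there is a corner then the structure constants are polynomials. Otherwise they converge absolutely wherever $q=\prod_i\alpha_i^{h_i}$ satisfies $|q|<1$.
\end{prop}

Compare \cite[Theorem~0.2]{GHK} and \cite[Theorem~A]{Painleve}.

\subsection{Counting curves}\label{sec:Y}

Take a smooth complete fan in $M_\R$ containing the $\rho_e$. We regard its toric surface as a compactification of $\Spec\C[M]$, in which $z^m$ has a pole of order $y\wedge m$ along the divisor $D_y$ of a primitive vector $y$. For $\alpha\in(\C^*)^n$, blow up in turn the points $1+\alpha_iz^{m_i}=0$ on the strict transforms of the $D_{m_i}$. We obtain a surface $Y_\alpha$ with exceptional classes $E_i$ and an anticanonical cycle $\partial Y=\sum D_y$, along which $\Omega$ has simple poles. Put $U_\alpha=Y_\alpha\setminus\partial Y$.

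By \eqref{eq:kink}, the divisor $F=\sum\nu(y)D_y$ has degree $r_e$ on $D_{m_e}$ and degree zero on the other $D_y$. So $F$ is nef and $F^2=\sum r_eh_e$.

Fix $p_1,p_2,p_3\in M$ with $p_1,p_2\ne0$, and refine the fan so that they lie on its rays. Write $|p_j|$ for the divisibility of $p_j$, with $|0|=0$, and $D_{p_j}$ for the divisor of its ray. If $p_1+p_2+p_3+m(b)=0$, there is a unique class $\beta_b$ with $\beta_b\cdot E_i=b_i$ and $\beta_b\cdot D_y=\sum_{p_j\in\N y}|p_j|$. For very general $\alpha$ the surface $U_\alpha$ contains no complete curve, so the following applies.

\begin{thm}[{Mandel \cite[Theorem~1.1]{Mandel2}}]\label{thm:mandel}
Let $\alpha$, $y_0\in U_\alpha$ and $o_0,\dots,o_3\in\P^1$ be very general. The coefficient $N_b$ of $\alpha^b$ in $\langle\vt_{p_1}\vt_{p_2}\vt_{p_3}\rangle$ is the number of maps $\P^1\to Y_\alpha$ of class $\beta_b$ which send $o_0$ to $y_0$, have contact order $|p_j|$ with $D_{p_j}$ at $o_j$, and meet $\partial Y$ nowhere else. These maps avoid the nodes of $\partial Y$.
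\end{thm}

Call a function of $b$ \emph{small} if it is at most $\exp(C+C\sqrt{|b|})$ for some constant $C$, where $|b|=\sum b_i$.

\begin{lem}\label{lem:growth}
If there is no corner then $N_b$ is small.
\end{lem}

\begin{proof}
\emph{Step 1.} Consider the blow-up of $\P^2$ in nine general points. We claim that, for fixed $l=-K\cdot\beta$, the genus zero invariants $\GW(\beta)$ of degree $d\geq 1$ are at most $\exp(C\sqrt d)$.

If $l=1$ then $\beta=\beta'-gK$, where $2g=\beta^2+1$ and $\beta'$ is the class of a section on a general rational elliptic surface. By \cite{BL}, $\GW(\beta)$ is the coefficient of $x^g$ in $\prod_{j\ge1}(1-x^j)^{-12}$. As $3g\le d$, the claim holds.

If $l\ge2$ and $\GW(\beta)\neq0$, some multiplicity $c$ of $\beta$ satisfies $0\le c<d$. Relation $R(i)^*$ in \cite[\S3]{GP} expresses $(c^2-d^2)\GW(\beta)$ as a combination of products $\GW(\beta_1)\GW(\beta_2)$ with $\beta_1+\beta_2=\beta$ and $-K\cdot\beta_j\ge1$. The number of terms and their coefficients are polynomially bounded in $d$. The claim follows by induction on $l$.

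\emph{Step 2.} Contract $(-1)$-curves of $\partial Y$ until the boundary is irreducible or has none. Call the result $(Y_0,\partial Y_0)$. The divisor $F$ descends, has positive coefficients, and is orthogonal to every boundary component. If $\partial Y_0$ is reducible, its components therefore have square at most $-2$, and $F\cdot K_{Y_0}=0$ forces equality. In either case $-K_{Y_0}$ is nef of square zero and proportional to $F$. So $Y_0$ is a blow-up of $\P^2$ in nine, possibly infinitely near, points.

Each map counted by $N_b$ is a cover, of bounded degree, of an integral rational curve through $y_0$. Fix the class $\beta$ of that curve. Its image $\beta_0$ in $Y_0$ has degree $O(|b|)$, and $l=-K\cdot\beta_0$ is bounded. Let $V\subset|\beta_0|$ be the closure of the set of integral rational curves with free normalization. It has pure dimension $l-1\geq1$, and its degree is the number of its members through $l-1$ general points. These members deform to the general nine-point blow-up, where $\GW(\beta_0)$ is enumerative \cite[Theorem~4.1]{GP}. So $\deg V\le\GW(\beta_0)$ is small.

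\emph{Step 3.} For $j=2,3$ let $V_j\subset V$ be the set of integral rational curves of class $\beta$ through $y_0$ which meet $\partial Y$ in at most $j$ points, none of them a node. We claim that $\dim V_j\le j-2$.

In a family of maps with parameter $\tau$ and constant contact orders, $\Omega$ pulls back to $\eta\wedge d\tau$. Here $\eta$ is a $1$-form on $\P^1$ with at most simple poles at the contact points. The residue at a contact of order $c$ is $c\,\partial_\tau\log u$, where $u$ is the co-ordinate of its image on $\partial Y$. If the images do not move then $\eta=0$, and the curve does not move. The residue theorem gives one relation between the motions of the images. So curves meeting $\partial Y$ in at most $j$ points move in dimension at most $j-1$, and passing through $y_0$ is one further condition. This proves the claim.

The restrictions of a member of $|\beta|$ to the $D_{p_i}$ are binary forms of bounded degree, linear in its equation. So $V_j$ is open in an intersection of $V$ with hypersurfaces of bounded degree. By the refined B\'ezout theorem, the cardinality of $V_2$ and the degree of the one-dimensional part of $V_3$ are small.

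\emph{Step 4.} The normalization of the image of a counted map has two or three points over $\partial Y$, since curves with one such point are rigid. If it has two, the image lies in $V_2$. The map is then determined by its zeros, its poles and the choice of a branch through $y_0$, so the number of these maps is small.

If it has three, the map is totally ramified over three points, so it is birational onto a member of $V_3$. Put $(o_1,o_2,o_3)=(0,1,\infty)$ and let $o_0$ vary. The maps form a curve $\Gamma$, of polynomially bounded degree over $V_3$. The co-ordinates $u_1,u_2$ of the first two contact points have small degree on $\Gamma$, because passing through a given point is a linear condition. Since $o_0$ always maps to $y_0$, the form $\eta$ vanishes at $o_0$. Hence
\[
(o_0-1)\,|p_1|\dlog u_1+o_0\,|p_2|\dlog u_2=0\quad\text{on }\Gamma.
\]
By Step 3, $(u_1,u_2)$ is non-constant on each component. So $o_0$ is a M\"obius transform of the logarithmic Gauss map of the image curve, and its degree on $\Gamma$ is at most $(\deg u_1+\deg u_2)^2$. This degree is the number of remaining maps.
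\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:convergence}]
The series $\langle\vt_p\vt_{-p}\rangle$ has constant term $1$. By positivity, $c^p_{p_1p_2}$ is therefore dominated by $\langle\vt_{p_1}\vt_{p_2}\vt_{-p}\rangle=\sum N_b\alpha^b$. The classes $\beta_b$ lie in one coset of the lattice $\Lambda$ orthogonal to all the $D_y$. If $N_b\ne0$ then $\beta_b^2\geq0$.

If there is a corner then $F^2>0$. So $\Lambda$ is negative definite and the sum is finite.

Otherwise $\Lambda$ is negative semi-definite, with radical spanned by $F$. Write $\beta_b=\beta_*+kF+\lambda$, where $\beta_*$ is fixed and $\lambda$ lies in a fixed complement of the radical. The inequality $\beta_b^2\ge0$ bounds $k$ from below and gives $|\lambda|=O(1+\sqrt{|k|})$. As $F\cdot E_i=h_i$, Lemma~\ref{lem:growth} shows that for $\alpha\in(\C^*)^n$ the terms with a given $k$ contribute at most $|q|^k\exp O(1+\sqrt{|k|})$. So the series converges absolutely if $0<|q|<1$. Being a power series, it also converges where $q=0$.
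\end{proof}

\subsection{The boundary}\label{sec:boundary}

We write $A_\alpha$, $R_\alpha$ and $(X_\alpha,D_\alpha)$ for the fibers at a point $\alpha$. Note that $R/(s)=\gr A$.

Suppose that there is no corner, and that $0<|q|<1$. At a base point of $\tilde B$ choose monomials $x,w$ whose exponents form a basis, with $d\nu=0$ and $d\nu=-1$ respectively. The exponent of $x$ pairs with the normal to $\rho_e$ to give $\pm h_e$, with the same sign for all $e$. By \eqref{eq:transport} and Lemma~\ref{lem:develop}, a generator of the deck group therefore acts by
\[
\gamma\colon(x,w)\mapsto(qx,\chi x^{-\delta}w),
\]
where $\chi$ is a monomial in $\alpha$. The sign of the exponent $-\delta$ is forced, because $\Theta_p=\sum_{j\in\Z}(\gamma^j)^*z^{\tilde p}$ involves no negative powers of $\alpha$.

The quotient $L=(\C^*\times\C)/\gamma$ is a line bundle of degree $\delta$ on $E=\C^*/q^\Z$. The $\delta d$ series $\Theta_p$ with $\nu(p)=d>0$ are the classical theta basis of $H^0(E,L^d)$. Taking top terms in Lemma~\ref{lem:broken}(1) is multiplicative, so
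\begin{equation}\label{eq:gr}
\gr A_\alpha\cong G:=\bigoplus_{d\ge0}H^0(E,L^d),\qquad\vt_p\mapsto\Theta_p.
\end{equation}

\begin{lem}\label{lem:fg}
The rings $R_\alpha$ are generated in degrees bounded independently of $\alpha$. Hence $\cX_P\to S_P$ is flat and projective.
\end{lem}

\begin{proof}
It suffices to treat $\gr A_\alpha$. After lowering the weights we may assume that $\alpha\in(\C^*)^n$. The ring \eqref{eq:gr} is generated in degrees at most $3$.

If there is a corner, taking top terms embeds $\gr A$, over $\C[\alpha^{\pm1}]$, in the product of the monoid rings of the cones $\sigma$, taken modulo the deck group. The image contains all monomials interior to the cones. For a corner $\rho_e$, the image of $\vt_{m_e}$ is the sum of the two monomials on the two sides of $\rho_e$. Their product is zero or interior, so both are integral over $\gr A$. The product ring is therefore finite over $\gr A$, which is finitely generated by the Artin--Tate lemma.

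Each $R_d$ is free of finite rank, so the last claim follows from Nakayama's lemma.
\end{proof}

\begin{remark}\label{rem:sharp}
For a T-polygon the boundary has $j$-invariant $j(q)$. So the family of pairs cannot be continued across any point with $|q|=1$.
\end{remark}

\section{Polygons with Corners}\label{sec:corners}

In this section the weighted polygon has a corner. For a Laurent polynomial $f$, let $\psi_f(y)$ be the maximum of $0$ and of the numbers $y\wedge m$, where $m$ runs over the exponents of $f$. For primitive $y$ this is the pole order of $f$ along $D_y$. The local equations of the blow-ups show that $\cO(U_\alpha)$ is the ring of mutable Laurent polynomials.

\subsection{Theta functions as Laurent polynomials}

\begin{lem}\label{lem:laurent}
There is an algebra homomorphism $\vt_p\mapsto\vt_p^+\in\C[\alpha][M]$ such that $\vt^+_p$ is mutable, $\vt_p^+\equiv z^p$ modulo $\alpha$, and $\psi_{\vt_p^+}=\psi(\cdot,p)$. If $y$ has irrational slope and $\psi(y,p)>0$, the term of $\vt_p^+$ maximizing $y\wedge m$ is the term $z^{\tilde p}$ of Lemma~\ref{lem:broken}(2).
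\end{lem}

\begin{proof}
Choose a Euclidean norm on $M_\R$. Translate each initial line to $\{y:y\wedge m_e=-\|m_e\|\}$, which is tangent to the unit circle, and let $\mathfrak D'$ be the consistent diagram that these lines generate. By induction on the order, a wall carrying $\alpha^bz^{m(b)}$ lies on the line
\begin{equation}\label{eq:lines}
y\wedge m(b)=-\sum_ib_i\|m_i\|.
\end{equation}
By the triangle inequality, the only walls meeting the closed unit disc are the initial ones. Let $\vt_p^+$ be the theta function of $\mathfrak D'$ inside the disc. By (T1) its coefficients are non-negative.

Work to a finite order. Far from the origin, $\mathfrak D'$ consists of bundles of parallel walls whose products are the walls of $\mathfrak D$ \cite[\S1.4]{GPS}. By \eqref{eq:lines}, the wedge product of the position and the exponent of a broken line changes by a bounded amount along the line. So a broken line ending far out in an irrational direction $y$ stays far from the origin, and the theta function of $\mathfrak D'$ there is $\vt_p(y)$. Thus $\vt_p(y)$ is obtained from $\vt_p^+$ by crossing the walls which meet $\R_{>0}y$. In particular $\vt_p\mapsto\vt_p^+$ is a homomorphism.

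By \eqref{eq:lines} these walls have $y\wedge m(b)<0$. So $\vt^+_p$ and $\vt_p(y)$ have the same leading term with respect to $y\wedge(\cdot)$. Lemma~\ref{lem:broken}(2) now gives the claims about $\psi$, and shows that $\vt_p^+$ has finitely many exponents. The coefficient of $z^m$ in $\vt_p^+$ is dominated by the constant term of $\vt_p^+\vt_{-m}^+$, which is the polynomial $\langle\vt_p\vt_{-m}\rangle$. So $\vt_p^+\in\C[\alpha][M]$.

Finally, let $F_j$ be the part of $\vt_p^+$ with $m_e\wedge m=j>0$. Leaving the disc at its point of tangency with the line of $f_e$ replaces $F_j$ by $F_jf_e^{-j}$. This is part of a theta function, so it has non-negative coefficients. It is therefore dominated by its multiple $F_j$, and is a polynomial. (This positivity argument is that of \cite[\S7]{GHKK}.)
\end{proof}

\begin{prop}\label{prop:basis}
For $\alpha\in(\C^*)^n$ the $\vt_p^+$ form a basis of $\cO(U_\alpha)$. If $f=\sum c_p\vt_p^+$ is non-zero then
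\begin{equation}\label{eq:diagonal}
\psi_f=\max_{c_p\ne0}\psi(\cdot,p).
\end{equation}
The same statements hold for the $\C[\alpha]$-module of mutable elements of $\C[\alpha][M]$.
\end{prop}

\begin{proof}
For $y$ of irrational slope, the $\vt_p^+$ with $\psi(y,p)>0$ have distinct leading exponents, and their leading coefficients are monomials in $\alpha$. This gives \eqref{eq:diagonal} and linear independence.

Let $f$ be mutable and non-constant, and let $\Delta_f$ be the convex hull of its exponents and $0$. If $\psi_f(m_e)=j>0$ then the corresponding face of $\Delta_f$ has length at least $k_ej$. By \eqref{eq:kink}, $\psi_f$ is convex on $B$.

Choose $y$ of irrational slope with $\psi_f(y)>0$, and let $m$ be the vertex of $\Delta_f$ with $y\wedge m=\psi_f(y)$. Regard $m$ as a point $\tilde p\in H_y$, with image $p\in B$. On the half-plane $\{y'\in\tilde B:\tilde p\in H_{y'}\}$ the convex function $\psi_f$ agrees with $(\cdot)\wedge\tilde p$ near $y$, so it dominates this function everywhere. Hence $\psi(\cdot,p)\le\psi_f$, with equality at $y$.

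It follows that the exponents of $\vt_p^+$ lie in $\Delta_f$, and that $z^m$ occurs in $\vt_p^+$ with an invertible coefficient. Subtracting a multiple of $\vt_p^+$ from $f$ removes the vertex $m$. By induction on the number of lattice points of $\Delta_f$, the $\vt^+_p$ span.

The same proof works over $\C[\alpha^{\pm1}]$. Since $\vt_p^+\equiv z^p$ modulo $\alpha$, the $\vt_p^+$ stay linearly independent modulo each $\alpha_i$. So if $f\in\C[\alpha][M]$ then its coefficients $c_p$ have no poles.
\end{proof}

By Lemma~\ref{lem:dual} and \eqref{eq:diagonal},
\begin{equation}\label{eq:closed}
A_{\le d}=\{f\text{ mutable}:\psi_f(y_\sigma)\le d\text{ for all }\sigma\},
\end{equation}
both over $\C[\alpha]$ and at each point of $(\C^*)^n$. Taking symmetric functions of the roots proves Theorem~\ref{thm:explicit}(1).

\subsection{The fibers}

\begin{prop}\label{prop:nodal}
If $P$ is Fano and $\alpha\in(\C^*)^n$ then $(X_\alpha,D_\alpha)$ is a del~Pezzo pair with anticanonical ring $R_\alpha$. The surface $U_\alpha$ is the minimal resolution of $X_\alpha\setminus D_\alpha$.
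\end{prop}

\begin{proof}
Include the $y_\sigma$ in the fan of $Y_\alpha$. As $F$ is big and supported on $\partial Y$, the ring $\cO(U_\alpha)$ has fraction field $\C(M)$. By \eqref{eq:closed}, $R_\alpha$ is an intersection of valuation rings, so it is normal. Moreover, every prime divisor of $X_\alpha$ is either a divisor of $U_\alpha$ or one of the $D_{y_\sigma}$. The latter make up $D_\alpha$, and $R_{\alpha,d}=H^0(X_\alpha,dD_\alpha)$. So $D_\alpha$ is $\Q$-Cartier and ample, and the divisor of $\Omega$ is $-D_\alpha$.

Since every prime divisor of $X_\alpha$ appears on $Y_\alpha$, the birational map $Y_\alpha\to X_\alpha$ is a morphism. It is crepant for the two boundaries, so $(X_\alpha,D_\alpha)$ is log canonical. Along each $D_y$ some $\vt_p^+$ has a pole, so $\partial Y$ is the preimage of $D_\alpha$. Hence $U_\alpha$ is a crepant resolution of $X_\alpha\setminus D_\alpha$, and all log canonical centers lie on the $\Q$-Cartier divisor $D_\alpha$. So $X_\alpha$ is log terminal.
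\end{proof}

\begin{prop}\label{prop:allnodal}
Let $(X,D)$ be a del~Pezzo pair. Either $D$ is a smooth elliptic curve in the smooth locus of $X$ and $X$ is Gorenstein, or $(X,D)$ is a fiber of $(\cX_P,\cD_P)$ for some Fano polygon $P$.
\end{prop}

\begin{proof}
On the minimal resolution $\pi\colon\tilde X\to X$ write $K_{\tilde X}+\tilde D=\pi^*(K_X+D)$. The divisor $\tilde D$ is effective and integral, hence reduced and nodal. It is the preimage of $D$, so it is connected. Thus it is a smooth elliptic curve, which gives the first alternative, or a cycle of rational curves.

In the second case some blow-up of $(\tilde X,\tilde D)$ in nodes has a toric model \cite[Proposition~1.3]{GHK}. That is, it is a pair $(Y_\alpha,\partial Y)$ for some rays, some weights and some $\alpha\in(\C^*)^n$. A multiple of the pull-back of $D$ is a nef and big divisor with positive integer coefficients on all of $\partial Y$. By \eqref{eq:kink} it defines a weighted polygon with a corner. So Proposition~\ref{prop:basis} applies to $\cO(U_\alpha)=\cO(X\setminus D)$. Note that $B$, $\psi$ and $\vt^+_p$ depend only on the rays and weights.

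Let $y_j$ be the primitive vectors of the components of $D$, and put $\nu=\max_j\psi(y_j,\cdot)$. This function is convex on $B$. It is positive, since if $\nu(p)=0$ for a lattice point $p\neq0$ then $\vt_p^+$ is a non-constant regular function on $X$. Its slopes are of the form $\tilde y_j\wedge(\cdot)$, so they are primitive. Hence $\nu$ defines a Fano polygon $P$, and our weights are at most $\lfloor\ell_e/h_e\rfloor$. By \eqref{eq:diagonal}, the $\vt_p^+$ with $\nu(p)\le d$ form a basis of $H^0(X,dD)$. So $(X,D)$ is the fiber of $\cX_P$ at which the roots are the given $\alpha_i$, completed by zeros. This point lies in $S_P$, because by Lemma~\ref{lem:develop} the function $\nu$ must have a corner on $B$.
\end{proof}

\section{Polygons without Corners}\label{sec:smooth}

In this section $P$ is a T-polygon and $0<|q|<1$. By \eqref{eq:gr}, $X_\alpha$ is smooth along $D_\alpha=E$, the normal bundle is $L$, and $\vt_p$ has leading term $\Theta_p$ along $E$.

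We begin with $\alpha$ general and close to $0$. By Lemma~\ref{lem:vertex}, $X=X_\alpha$ is then a smooth del~Pezzo surface. It has Euler number $n$, since the Milnor fiber at the vertex $e$ has Euler number $k_e$. The formal form $\Omega$ generates $\omega(\cD)$, and its residue is $\pm\dlog x$. This normalization singles out an analytic generator, so $\Omega$ converges. Put $U=X\setminus E$.

\subsection{Periods of thimbles}

Order the edges cyclically, starting from the base point of \S\ref{sec:boundary}. Let $\zeta_i$ be the transport of $\alpha_iz^{m_i}$ back to the base point. By \eqref{eq:transport},
\begin{equation}\label{eq:zeta}
\zeta_i=\alpha_i\cdot(\text{a monomial in the roots of earlier edges})\cdot x^{c_i}w^{-h_i}
\end{equation}
for some $c_i\in\Z$.

Let $\mathcal A\subset E$ be an annulus on which $x$ is a co-ordinate. Extend $x$ and $w$ to holomorphic co-ordinates on $X$ near $\mathcal A$, so that $E=\{w=0\}$ and $dw$ is the given fiber co-ordinate on $L$. Let $\Gamma(c)$ be a continuous family of $2$-chains in $U$, for large $c$, whose boundary is a circle generating the homology of the annulus $\{\zeta_i=c\}$. Near $\mathcal A$ we have $\Omega=\pm(1+O(w))\dlog x\wedge\dlog w$. So, for one orientation of $\Gamma$, the limit
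\[
\varpi(\Gamma)=\lim_{c\to\infty}c^{-1}\exp\Big(\frac1{2\pi\mathrm i}\int_{\Gamma(c)}\Omega\Big)\in\C^*
\]
exists. It does not depend on how $x$ and $w$ are extended. It does depend on the identification of $L$ with the normal bundle: replacing $w$ by $\lambda w$ multiplies it by $\lambda^{h_i}$.

In the model of Lemma~\ref{lem:vertex} put $W=v^h$, so that $\zeta_i=\alpha_i/W$ for $i\in I_e$. The circles $|u_-|=|u_+|$ over a path from $W=-\alpha_i$ to $W=\alpha_i/c$ sweep out a disc, the \emph{thimble} $\Gamma_i(c)$. In the model, the integral of $\Omega$ over it is $2\pi\mathrm i\log(-c)$. The model is only a formal chart of $\cX$, so the next lemma needs proof.

\begin{lem}\label{lem:thimble}
The thimbles in $X_\alpha$ satisfy $\varpi(\Gamma_i)=-1$.
\end{lem}

\begin{proof}
On the boundary $\{u_-u_+=a_e\}$ and its normal bundle, the formal chart is given by the series $\Theta_pv^{\nu(p)}$. Each is a sum of distinct monomials in $u_\pm$ and $\alpha$, so it converges near the origin. Thus the chart converges on the boundary, and the function $\alpha_i/W$ on its normal bundle is the function $\zeta_i$ on $L$.

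By Artin approximation \cite{Artin}, the formal chart agrees to any given order with an analytic isomorphism of germs which commutes with the projections to the base and preserves the boundaries. We use this isomorphism to define the thimbles in $X_\alpha$. In the analytic chart, $\Omega$ is $\Phi$ times the form of the model, and $\zeta_i=\Psi\alpha_i/W$ on the normal bundle. Here $\Phi$ and $\Psi$ are holomorphic germs, equal to $1$ to an order which tends to infinity with the order of approximation.

Write a bar for the average over the circle action $(e^{\mathrm i\theta}u_-,e^{-\mathrm i\theta}u_+)$. Then $\bar\Phi$ is a convergent series in $W$ and $\alpha$. It equals $1$ at $W=0$, since the two residues have the same period. Integrating over the circles first gives
\[
\varpi(\Gamma_i)=-\exp\Big(-\int_{-\alpha_i}^0(\bar\Phi-1)\frac{dW}W-\overline{\Phi\log\Psi}\,\big|_{W=0}\Big).
\]
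The exponent is a convergent series in $\alpha$, and its order of vanishing tends to infinity with the order of approximation. Two charts which agree to high order give isotopic thimbles along a general line through $\alpha=0$, close to $0$. So the series does not depend on the chart, and it is zero.
\end{proof}

The group $H_2(U)$ is an extension of $K^\perp\subset\Pic X$ by the group of tubes over $1$-cycles of $E$. Let $\mathbf t$ be the tube over a circle $|x|=\text{const}$. Then $H_2(U)/\Z\mathbf t$ has rank $(n-3)+1=n-2$.

\begin{lem}\label{lem:periods}
The periods of $\Omega$ over a basis of $H_2(U)/\Z\mathbf t$ are affine-linear functions of $\log\alpha$, with linearly independent linear parts.
\end{lem}

\begin{proof}
In the convergent boundary charts the vanishing circle at $e$ is given by $|x|^{\pm1}=|a_e|^{h_e/2}\prod_{e'<e}|a_{e'}|^{h_{e'}}$. So all these circles lie in one annulus $\mathcal A\subset E$. Multiplying $w$ by a function $1+O(w)$, we may assume that $\Omega=\pm\dlog x\wedge\dlog w$ near $\mathcal A$.

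Let $b\in\Z^n$ be such that $\zeta^b=\prod\zeta_i^{b_i}$ does not involve $x$ or $w$. Then $\sum b_i\Gamma_i(c)$ can be closed up by a chain in the punctured neighbourhood of $\mathcal A$. In the co-ordinates $(x,w)$, the value of $\exp(\frac1{2\pi\mathrm i}\int\Omega)$ on this chain is a constant times $\prod(\zeta_i/c)^{b_i}$. By Lemma~\ref{lem:thimble}, its value on the closed cycle is a constant times $\zeta^b$.

By \eqref{eq:zeta}, $\zeta^b$ is a monomial in $\alpha$ whose exponent is the image of $b$ under a unitriangular matrix. The vectors $b$ form a lattice of rank at least $n-2$. So the cycles constructed span $H_2(U)/\Z\mathbf t$ rationally, and the lemma follows.
\end{proof}

\subsection{The fibers}

Let $\tilde S\subset\C^n$ be the half-space of vectors $\log\alpha$ with $|q|<1$. It is the universal cover of $\{0<|q|<1\}$. Fix a small ball $O\subset\tilde S$ over which the discussion above applies.

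\begin{prop}\label{prop:smooth}
There is a smooth family $X'\to\tilde S$ of weak del~Pezzo surfaces, containing $E$ as an anticanonical curve, whose anticanonical model is the pull-back of $\cX$.
\end{prop}

\begin{proof}
\emph{Step 1: the family $X'$.} A line bundle of degree $j$ on $E$ has a factor of automorphy $cx^{-j}$. For the restriction of a class in $K^\perp$, Abel's theorem says that $c^{\pm1}$ is $\exp(\frac1{2\pi\mathrm i}\int\Omega)$, taken over a lift of the class to $H_2(U)$. For the restriction $L$ of $-K$, the constant $c$ is a monomial in $\alpha$. These classes span $\Pic X$ rationally. By Lemma~\ref{lem:periods}, $\log c$ is therefore affine-linear on $O$ for every class. So the homomorphism $\Pic X\to\Pic E$ extends over $\tilde S$.

Suppose that $X$ is a blow-up of $\P^2$. Embed $E$ in $\P^2$ by the image of the class of a line, and blow up in turn the points of $E$ given by the exceptional classes. If instead $X=\P^1\times\P^1$, the rulings give bundles $L_1,L_2$ on $E$, and we take $\P(\varphi_*L_2)$, where $\varphi\colon E\to\P^1$ is defined by $L_1$. In both cases we get a smooth family $X'\supset E$ over $\tilde S$ which agrees with $\cX$ over $O$. The curve $E$ is anticanonical and $E^2=\delta>0$, so the fibers are weak del~Pezzo surfaces.

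\emph{Step 2: the normal bundle.} By construction the normal bundle of $E$ in $X'$ is isomorphic to $L$. Choose an isomorphism over the contractible Stein manifold $\tilde S$, and let $w'$ be the resulting co-ordinate. Over $O$ we have $w=\lambda w'$ for a holomorphic function $\lambda$ on $O$.

The family $(X',E)$ is topologically trivial, so the thimble $\Gamma_1$ extends over $\tilde S$. Its period $\varpi'(\Gamma_1)$, computed with $w'$ and the $2$-form of residue $\pm\dlog x$, is a nowhere vanishing holomorphic function on $\tilde S$. By Lemma~\ref{lem:thimble}, $\lambda^{h_1}\varpi'(\Gamma_1)=-1$ on $O$. So $\lambda$ extends to a nowhere vanishing holomorphic function on $\tilde S$. Rescaling $w'$, we may assume that $\lambda=1$.

\emph{Step 3: the isomorphism.} Let $A'$ be the filtered algebra with $A'_{\le d}=H^0(X',dE)$. Since $H^1(X',dE)=0$ for $d\ge0$, we have $\gr A'=G$. Split the filtration over $\tilde S$. Then $A$ and $A'$ are two holomorphic families of products on $G$, each differing from the product of $G$ by terms of negative degree. By Step 2, the isomorphism $A\to A'$ over $O$ has the form $1+\tau_1+\tau_2+\cdots$, where $\tau_j$ has degree $-j$. We show by induction that each $\tau_j$ extends over $\tilde S$.

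Multiplicativity in degree $-j$ says that
\begin{equation}\label{eq:leibniz}
\tau_j(fg)-f\tau_j(g)-\tau_j(f)g=\epsilon_j(f,g),
\end{equation}
where $\epsilon_j$ is built from the two products and $\tau_1,\dots,\tau_{j-1}$. So $\epsilon_j$ is holomorphic on $\tilde S$. No fiber of $G$ has a non-zero derivation of degree $-j$, as this would be a section of an extension of $T_E\otimes L^{-j}$ by $L^{-j}$. Truncate \eqref{eq:leibniz} at any total degree above those of the generators and relations of $G$. Its left side then defines a map of vector bundles on $\tilde S$ which is injective on every fiber. The section $\epsilon_j$ lies in the image over $O$, hence everywhere. So $\tau_j$ extends, and $A\cong A'$ over $\tilde S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}(2)]
The first claim is Proposition~\ref{prop:smooth}. Let $(X_1,D_1)$ be a pair as in the second. By the first paragraph of the proof of Proposition~\ref{prop:allnodal}, $X_1$ is Gorenstein. Its minimal resolution is a weak del~Pezzo surface deformation equivalent to $X$. So it arises by the construction of Step 1 from $D_1$ and a degree-preserving homomorphism $\Pic X\to\Pic D_1$. Up to a translation of $D_1$, this homomorphism is determined by its restriction to $K^\perp$.

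Now $\log q$, which is the period of the second tube up to a constant, and the periods of lifts of a basis of $K^\perp$ are the $n-2$ independent affine-linear functions of Lemma~\ref{lem:periods}. On $\tilde S$ they take every value with $|q|<1$. So $(X_1,D_1)$ is a fiber.
\end{proof}

\section{The Map to Moduli}\label{sec:moduli}

We use $\Q$-Gorenstein in the sense that all reflexive powers of the dualizing sheaf are flat and commute with base change. The stack of $\Q$-Gorenstein families of log del~Pezzo surfaces is smooth; see \cite[Proposition~3.1]{HP} and \cite[Lemma~6]{ACC}. By Kawamata--Viehweg vanishing, $\cM$ is open in a projective bundle over it. So $\cM$ is smooth.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) By Lemma~\ref{lem:fg} the family is flat and projective. At a given point, lower the weights so that no root vanishes. Propositions~\ref{prop:nodal} and~\ref{prop:smooth} show that the fiber is a del~Pezzo pair with anticanonical ring $R_\alpha$. The sheaves $\cO(d)$ on $\Proj R$ are flat over $S_P$ and restrict to $\cO(-dK)$ on the fibers. The second direct image of $\cO(-1)$ is therefore a line bundle which commutes with base change. Locally on $S_P$, relative duality gives a map $\cO(-1)\to\omega_{\cX_P/S_P}$ which is an isomorphism on fibers. So the family is $\Q$-Gorenstein.

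(2) The logarithmic tangent sheaf of $X_P$ is trivial, so its higher cohomology vanishes. The first-order deformations of the pair are thus the direct sum of the local ones at the vertices. The canonical cover at $e$ is $\{u_-u_+=v^{\ell_e}\}$, with boundary $\{v=0\}$. Its first-order deformations as a pair are parametrized by $\C[v]/(v^{\ell_e})$, and the equivariant ones by the span of the $v^{\ell_e-jh_e}$ with $1\le j\le k_e$. By Lemma~\ref{lem:vertex} our family has local equation
\[
u_-u_+=v^{\ell_e}+\sum_{j=1}^{k_e}a_{e,j}v^{\ell_e-jh_e}.
\]
So the Kodaira--Spencer map at $0$ is bijective. As the base is smooth, the family is miniversal.

(3) By (2), $\cM$ has dimension $n-2$ at the toric pair, and hence along the image of the connected space $S_P$. The torus $T=\Hom(M,\C^*)$ acts on the family, with weight $p$ on $\vt_p$ and weight $-m_i$ on $\alpha_i$.

Let $(X,D)$ be the fiber at a point $a$, and let $U$ be the minimal resolution of $X\setminus D$. Let $I$ index the non-zero roots, and let $\varrho$ be the rank of the span of the $m_i$ with $i\in I$. This is the dimension of the orbit of $a$. Contraction with $\Omega$ identifies the Lie algebra of $\Aut(X,D)$ with the space of logarithmic $1$-forms on $U$. This space is zero if $D$ is smooth. Otherwise $U=U_\alpha$, and it is spanned by the $\dlog z^m$ such that $m\wedge m_i=0$ for all $i\in I$. In both cases
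\[
\dim\Aut(X,D)=2-\varrho,\qquad\dim\Def(X,D)=n-\varrho.
\]
In particular $\varrho$ depends only on the isomorphism class of the pair.

On the stratum where $I$ is fixed, the exponentiated periods of $\Omega$ on $U$ give $|I|-\varrho$ independent $T$-invariant monomials in the roots. If $D$ is smooth this follows from Lemma~\ref{lem:periods} and Proposition~\ref{prop:smooth}. For $U_\alpha$ they are the monomials $\pm\alpha^b$ with $m(b)=0$, by the standard computation of periods from a toric model \cite{GHK2}. An isomorphism class determines its periods up to countably many choices. So the points with fiber isomorphic to $(X,D)$ form countably many $T$-orbits, each of dimension $\varrho$. The map $(S_P,a)\to\Def(X,D)$ of smooth germs thus has a fiber of the least possible dimension, and it is flat.

Stabilizers in $T$ act faithfully on the fibers. So $[S_P/T]\to\cM$ is a representable map of smooth stacks of the same dimension, and its ramification locus is a divisor. By (2) this divisor contains none of the hyperplanes $\{a_{e,k_e}=0\}$. Suppose that no root vanishes and that $X\setminus D$ is smooth. Then the periods are functions on $\Def(X,D)$, and they pull back to $n-\varrho$ functions with independent differentials. So there is no ramification at such a point. The ramification locus therefore lies in the closure of the set where $X\setminus D$ has a du~Val singularity. This closure contains no fiber whose singularities are all $\Q$-Gorenstein rigid.

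For the converse, Proposition~\ref{prop:allnodal} leaves only the pairs with $X$ Gorenstein and $D$ smooth. Such an $X$ deforms to a smooth del~Pezzo surface, and each of the ten families of these contains a smoothing of $X_P$ for some T-polygon $P$ \cite{KNP}. Theorem~\ref{thm:explicit}(2) completes the proof.
\end{proof}

\section{Examples}

\subsection{The cubic surface}

Take $m_1=(1,0)$, $m_2=(0,1)$ and $m_3=(-1,-1)$, with $h_e=1$, $\ell_e=3$ and weights $k_e=1$. Write $x_i=z^{m_i}$, so that $x_1x_2x_3=1$. The vectors $y_\sigma$ are the $-m_i$. By \eqref{eq:closed}, $A_{\le1}$ is spanned by $1$ and
\[
X_1=x_1(1+\alpha_3x_3),\qquad X_2=x_2(1+\alpha_1x_1),\qquad X_3=x_3(1+\alpha_2x_2).
\]
Multiplying out gives
\[
X_1X_2X_3=1+\alpha_1\alpha_2\alpha_3+\alpha_1X_1+\alpha_2X_2+\alpha_3X_3.
\]
This is the equation obtained by scattering in \cite[\S11.3]{Prince}, at $t=1$.

\subsection{The quadric}\label{sec:quadric}

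For $X_P=\P^1\times\P^1$ all the $k_e$ equal $1$, and $S_P=\{|\alpha_1\alpha_2\alpha_3\alpha_4|<1\}$. By Theorem~\ref{thm:explicit}(2), the quadric cone with any smooth anticanonical curve is a fiber. By Proposition~\ref{prop:smooth} the family has a simultaneous resolution near that fiber, whereas the versal deformation of a node has none. So $S_P\to\cM$ is not smooth there.

\section{Conclusion}

A del~Pezzo surface with quotient singularities is produced from a Fano polygon by the Gross--Siebert algorithm if and only if it has a log canonical anticanonical divisor. The anticanonical ring of any such surface therefore has a basis of theta functions, whose structure constants are convergent counts of broken lines. Since flat maps are open, each family $\cX_P$ contains all small $\Q$-Gorenstein deformations of each of its fibers.

\end{document}
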